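\documentclass[12pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\afr}{\mathfrak{a}}
\newcommand{\PCob}{\underline{\Omega}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\hook}{\hookrightarrow}
\newcommand{\modmod}{/\!\!/}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
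\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Spivak's theorem for the cobordism rings\\ of singular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the derived algebraic cobordism ring of any finite dimensional Noetherian scheme with an ample line bundle has a presentation in terms of maps to smooth schemes. The result is integral and uses no desingularization. It follows that derived cobordism is the universal oriented cohomology theory on classical schemes, singular ones included. The main geometric input is that every derived regular embedding into such a scheme is a derived pullback of an embedding of smooth schemes. We also prove a moving lemma for cobordism classes on arbitrarily singular schemes.
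\end{abstract}

\tableofcontents

\section{Introduction}

Levine and Morel \cite{LM} constructed the universal oriented cohomology theory on smooth varieties in characteristic 0. To extend it to singular schemes one has to define pullbacks and products, and the classical methods for putting cycles in general position are not available there. The solution of Annala and Annala--Yokura \cite{AnBiv,AY,AnBase} is to allow quasi-smooth derived schemes as cycles and to take derived fibre products. This gives a ring $\Omega^*(X)$ for every finite dimensional Noetherian derived scheme $X$ with an ample line bundle. These rings satisfy the projective bundle formula, carry Chern classes and recover $K^0(X)$ \cite{AnChern,AnBase}. Recently Buchanan \cite{Bu} has shown that their value on a local ring is the Lazard ring $\Lb$, as conjectured in \cite{AnSp}.

The price is that both the generators and the relations are derived, even when $X$ is classical. Accordingly, the known universal property \cite{AnChern} compares derived cobordism only with theories that are already defined on derived schemes. It leaves open whether $\Omega^*$ solves the original problem, which was posed for ordinary schemes.

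A \emph{Spivak theorem} says that derived geometry does not change cobordism. Spivak \cite{Sp} proved this for manifolds, and Lowrey and Sch\"urg \cite{LS} proved it for algebraic bordism in characteristic 0, using resolution of singularities. Using alterations, Annala \cite{AnSp} showed that classical cycles generate algebraic bordism over fields and certain discrete valuation rings, once the residue characteristic is inverted. These algebraic results concern the homology theory, and so they determine $\Omega^*(X)$ only for regular $X$. The cobordism ring of a singular scheme is a different kind of object: like $K^0$, it is sensitive to nilpotents and is not homotopy invariant. In this article we prove Spivak's theorem for these rings, for both generators and relations.

\subsection{Summary of results}

Fix an excellent regular domain $k$ of finite Krull dimension, for example a field or $\Zb$. Let $\Cc_k$ be the $\infty$-category of finite dimensional Noetherian derived $k$-schemes with an ample line bundle, and let $\Sm_k$ be the category of smooth quasi-projective $k$-schemes. Objects of $\Cc_k$ need not be of finite type, so the case $k = \Zb$ covers every scheme mentioned above.

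A \emph{smooth cocycle} on $X$ is a diagram
$$Q \times X \xrightarrow{\ g\ } M \longleftarrow N,$$
where $Q$ is a product of projective spaces and $N \to M$ is a projective morphism in $\Sm_k$. It plays the role of a map from a suspension of $X$ to a Thom space. Let $\omega^*(X)$ be the group generated by smooth cocycles, modulo additivity, transversal pullback, suspension and the double point relation of Levine--Pandharipande (Definition \ref{OmegaDef}). For classical $X$, no derived scheme occurs in this definition.

\begin{thm*}[Theorem \ref{SpivakThm}]
For every $X \in \Cc_k$, the natural map $\omega^*(X) \to \Omega^*(X)$ is an isomorphism.
\end{thm*}

\noindent The construction of $\omega^*$ is a stabilized version of Fulton's definition \cite{Fu} of the Chow ring of a singular variety as a colimit over maps to smooth varieties. Its main consequence is the following.

\begin{thm*}[Theorem \ref{UnivThm}]
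Let $\Vc \subset \Cc_k$ be an admissible subcategory, for instance that of classical schemes, of classical quasi-projective $k$-schemes, or of regular schemes. Then $\Omega^*$ is the universal oriented cohomology theory on $\Vc$. Moreover, it maps uniquely to every presheaf of graded rings on $\Vc$ that extends an oriented theory on $\Sm_k$ and satisfies the projective bundle formula for trivial bundles.
\end{thm*}

\noindent Thus every oriented cohomology theory on classical schemes has virtual classes for projective quasi-smooth morphisms. In characteristic 0 the theorem characterizes $\Omega^*$ as the initial extension of the theory of Levine and Morel to singular schemes that satisfies the projective bundle formula (Corollary \ref{LMCor}).

Both theorems rest on a geometric statement in which no cobordism is needed.

\begin{thm*}[Theorem \ref{ModelThm}]
Let $V \hook P$ be a derived regular embedding in $\Cc_k$. Then there are a closed embedding $N \hook M$ in $\Sm_k$ and a morphism $P \to M$ with $V \simeq N \times_M P$. The same holds for flags of derived regular embeddings.
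\end{thm*}

\noindent Locally on $P$ this is the definition of a derived regular embedding. Globally, one has to deform $V$ along a smooth scheme containing $P$, and there are obstructions in every order. We remove them in two steps. First we extend $V$ to a derived complete intersection containing $P$, built by a procedure resembling Hochster's modifications \cite{Ho}. Then we construct a sufficiently general formal deformation by a variant of Elkik's lifting argument \cite{El}, and algebraize it with Popescu's theorem.

Our last results show that the cycles themselves can also be chosen classical.

\begin{thm*}[Theorem \ref{FlatThm} and Corollary \ref{MovingCor}]
For every $X \in \Cc_k$, the group $\Omega^*(X)$ is generated by pushforwards of products of first Chern classes along flat projective quasi-smooth morphisms. If $Y \to X$ is a morphism of classical Noetherian schemes, then $\Omega^*(X)$ is generated by classical projective lci morphisms $V \to X$ that are Tor-independent of $Y$.
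\end{thm*}

\noindent For Chow groups of smooth projective varieties in characteristic 0, generation by flat pushforwards is the theorem of Koll\'ar and Voisin \cite{KV}, who can moreover take the sources to be smooth; see Huang \cite{Hu} for cobordism in that setting. Our proof is an induction on fibre dimension, in the same spirit as \cite{Bu}. That Chern classes have classical representatives was shown in \cite[Proposition 3.4]{AnSp}.

We do not prove that the factor $Q$ can be omitted from smooth cocycles. Nor do we remove the inversion of the residue characteristic from the theorem of \cite{AnSp} on regular generators of bordism.

\subsection{Conventions}

Derived rings are simplicial commutative rings, and degrees of complexes are homological. Fibre products and tensor products of modules are derived, and undecorated products are over $k$. The bundle $\Pb(E)$ classifies lines in $E$. Schemes called \emph{smooth} without mention of a base are objects of $\Sm_k$.

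\section{Background}

Here we fix the definitions and settle some formal points.

\subsection{Algebraic cobordism}

For $X \in \Cc_k$, the \emph{precobordism ring} $\PCob^*(X)$ is generated by projective quasi-smooth morphisms $V \to X$. Relative virtual dimension $d$ corresponds to degree $-d$, and disjoint union to addition. The remaining relations are
\begin{equation}\label{DPEq}
[W_0] = [D_1] + [D_2] - [\Pb_{D_1 \times_W D_2}(\Oc(D_1) \oplus \Oc)],
\end{equation}
where $W \to \Pb^1 \times X$ is projective and quasi-smooth, $W_0$ is the fibre over $0$, and the fibre over $\infty$ is the sum of virtual Cartier divisors $D_1$ and $D_2$. First Chern classes obey a formal group law $x + y + xy\,G(x,y)$.

Let $\Dc = [\{xy = 0\}/\Gb_m^2]$, with branches $\Dc_1, \Dc_2$ and origin $\Dc_{12}$. A morphism $V \to \Dc$ determines line bundles $L_1, L_2$ on $V$ and pullbacks $V_1, V_2, V_{12}$. The \emph{cobordism ring} $\Omega^*(X)$ is the quotient of $\PCob^*(X)$ by the relations
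\begin{equation}\label{DecEq}
[V] = [V_1] + [V_2] + f^{12}_!\, G\big(c_1(L_1), c_1(L_2)\big),
\end{equation}
imposed whenever $V$, $V_1$ and $V_2$ are projective and quasi-smooth over $X$. Here $f^{12}$ is the map $V_{12} \to X$.

We use the following facts from \cite{AnChern,AnBase}; see also \cite[Section 2]{AnSp}.
\begin{enumerate}[(F1)]
\item Both theories have pullbacks, and pushforwards $f_!$ along projective quasi-smooth morphisms, satisfying base change and the projection formula. The projective bundle formula holds for $\Omega^*$ on $\Cc_k$ and for $\PCob^*$ on $\Sm_k$.
\item Chern classes in $\Omega^*$ are natural and nilpotent, and satisfy the Whitney formula. The top Chern class is the class of the derived vanishing locus of any section. The image of $\Lb$ in $\Omega^*(X)$ is spanned by schemes smooth over $X$.
\item A projective morphism to $X \in \Cc_k$ factors through a closed embedding into some $\Pb^n \times X$. High twists of a connective almost perfect sheaf by an ample line bundle are globally generated.
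\end{enumerate}

\subsection{Oriented cohomology theories}

\begin{defn}
A full subcategory $\Vc \subset \Cc_k$ is \emph{admissible} if it contains $\Spec(k)$ and every scheme that is smooth and quasi-projective over one of its objects.

An \emph{oriented cohomology theory} on $\Vc$ is a presheaf $A^*$ of commutative graded rings, sending finite disjoint unions to products, together with functorial pushforwards $f_!$ of degree $-d$ along the projective quasi-smooth morphisms $f$ in $\Vc$ of relative virtual dimension $d$. We require
\begin{enumerate}
\item the projection formula;
\item base change for derived Cartesian squares whose four corners lie in $\Vc$;
\item that $A^*(\Pb(E))$ is free over $A^*(X)$ on $1, \xi, \dots, \xi^{r-1}$ for every vector bundle $E$ of rank $r$ on $X \in \Vc$. Here $\xi = c_1(\Oc(1))$, and $c_1(L) := z^* z_!(1)$ with $z$ the zero section of $L$.
\end{enumerate}
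\end{defn}

\noindent If $\Vc$ consists of classical schemes, this definition is classical: quasi-smooth means lci, and derived Cartesian means Cartesian and Tor-independent. On $\Sm_k$ these are the axioms of \cite[Definition 1.1.2]{LM} without homotopy invariance. We write $[V] = f_!(1)$ for $f: V \to X$.

The next lemma is familiar under stronger hypotheses; compare \cite{LP,AI}.

\begin{lem}\label{FormalLem}
Let $A^*$ be an oriented cohomology theory on $\Sm_k$.
\begin{enumerate}
\item For a smooth divisor $D$ we have $[D] = c_1(\Oc(D))$. First Chern classes are nilpotent.
\item A natural class $\phi(L_1, \dots, L_m) \in A^*(X)$ attached to $m$-tuples of line bundles is a unique power series over $A^*(k)$ in the $c_1(L_i)$.
\item Relation \eqref{DPEq} holds in $A^*(W)$ if $W \to \Pb^1$ is a morphism in $\Sm_k$ for which $W_0$, $D_1$, $D_2$ and $D_1 \times_W D_2$ are smooth.
\end{enumerate}
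\end{lem}
\begin{proof}
1. Let $z: X \to \Pb(L \oplus \Oc)$ be the zero section, and write $z_!(1) = a + b\xi$. Since $\Oc(1)$ is trivial on the open subset $L$, the class $s^* z_!(1)$ is the same for all sections $s$ of $L$. Base change gives the first claim. In particular $c_1(\Oc) = 0$, and $h^{n+1} = 0$ for the hyperplane class $h$ of $\Pb^n$. Every line bundle is pulled back from $\Oc(1,-1)$ on some $\Pb^n \times \Pb^n$. The first Chern class of this bundle is a polynomial without constant term in the two hyperplane classes, so it is nilpotent.

2. The values on $(\Pb^n)^m$ determine the power series. After subtracting it, $\phi$ vanishes on tuples of globally generated bundles. We remove this hypothesis one variable at a time, suppressing the other variables. On $\Pb(L^\vee \oplus \Oc^{\oplus n})$ write $\phi(\Oc(1)) = \sum_{i=0}^n b_i \xi^i$. Restriction to $\Pb^{n-1} \times X$ shows that $b_i = 0$ for $i < n$. Restriction to $\Pb(L^\vee)$ then gives $\phi(L) = b_n c_1(L)^n$, which vanishes for large $n$.

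3. By part 2 there are power series with
$$c_1(L_1 \otimes L_2) = x + y + xy\,G(x,y), \quad c_1(L_1^\vee) = \iota(x), \quad [\Pb(L_1 \oplus \Oc)] = p(x),$$
where $x = c_1(L_1)$ and $y = c_1(L_2)$. The sections $Z_0$ and $Z_\infty$ of $\Pb(L_1 \oplus \Oc)$ satisfy $\Oc(Z_0) \cong L_1 \otimes \Oc(Z_\infty)$, and $Z_\infty$ has normal bundle $L_1^\vee$. Taking first Chern classes and pushing forward gives $1 = x\,p(x) + 1 + x\,G(x, \iota(x))$. This is an identity of power series, so $G(x, \iota(x)) = -p(x)$. Now apply the formula for $c_1(L_1 \otimes L_2)$ to $L_i = \Oc(D_i)$, and note that $L_2 \cong L_1^\vee$ on $D_1 \cap D_2$.
\end{proof}

\begin{prop}\label{RedundantProp}
For every $X \in \Cc_k$ we have $\PCob^*(X) = \Omega^*(X)$.
\end{prop}
\begin{proof}
We prove \eqref{DecEq} in $\PCob^*(X)$. The cotangent complex $\Lb_{V/\Dc \times X}$ restricts on $V_i$ to $\Lb_{V_i/\Dc_i \times X}$. The latter has Tor-dimension $\leq 1$, since $\Dc_i$ is a smooth stack and $V_i \to X$ is quasi-smooth. As the $V_i$ cover $V$, the former has Tor-dimension $\leq 1$ too.

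Let $\Wc$ be the classical blow up of $\Pb^1 \times \Dc$ along $\infty \times \Dc_{12}$. It is a divisor in a smooth stack, so $W = V \times_\Dc \Wc$ is projective and quasi-smooth over $\Pb^1 \times X$. The fibre of $\Wc$ over $\infty$ is the sum of two Cartier divisors: $\Dc_1 \sqcup \Dc_2$, and the singular conic $\{xy = 0\} \subset \Pb_{\Dc_{12}}(L_1 \oplus L_2 \oplus \Oc)$. They meet in two copies of $\Dc_{12}$. Hence \eqref{DPEq} reads
$$[V] = [V_1] + [V_2] + f^{12}_!\, \phi(L_1, L_2),$$
where $\phi$ is the class of the conic bundle minus the classes of two $\Pb^1$-bundles. This is a natural class attached to pairs of line bundles. Every such pair is pulled back from a smooth scheme, so by Lemma \ref{FormalLem} the class $\phi$ is a power series $\Phi$ in the first Chern classes. Taking for $V$ the sum of two hyperplanes, one from each factor of $X = \Pb^n \times \Pb^n$, gives $x + y + xy\,G = x + y + xy\,\Phi$. Thus $\Phi = G$.
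\end{proof}

\subsection{Deformations and limits}\label{DefSubSect}

We use three standard facts about derived rings. They also apply to graded rings and to sheaves.

\emph{Obstructions} \cite[Section 5.1]{CS}. Let $A' \to A$ be a square-zero extension by a connective module $I$. The obstruction to lifting an $A$-algebra $B$ to $A'$ lies in $\Ext^2_B(\Lb_{B/A}, B \otimes_A I)$ and is natural in the extension. If it vanishes, the lifts form a torsor under the corresponding $\Ext^1$.

\emph{Patching} \cite[Theorem 16.2.0.2]{SAG}. If $A_1 \to A \leftarrow A_2$ are surjective on $\pi_0$, then connective modules over $A_1 \times_A A_2$ are equivalent to pairs of connective modules over the $A_i$ identified over $A$.

\emph{Limits.} Finitely presented algebras, and equivalences between them, over a filtered colimit come from a finite stage. In particular, derived regular embeddings into a cofiltered limit of quasi-compact separated derived schemes with affine transition maps come from a finite stage.

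\begin{lem}\label{LocalLem}
Let $Y_0 \hook Y$ be a closed embedding, and let $W \to Z$ be a map of derived schemes affine over $Y$ whose base change $W_0 \to Z_0$ to $Y_0$ is a derived regular embedding.
\begin{enumerate}
\item If $Y_0$ and $Y$ have the same truncation, then $W \to Z$ is a derived regular embedding.
\item If $\Oc_W$ and $\Oc_Z$ are perfect over $Y$, then this holds over an open neighbourhood of $Y_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Work near a point of $Y_0$. By Nakayama's lemma the fibre $F$ of $\Oc_Z \to \Oc_W$ is connective, so local equations of $W_0$ lift to elements $f_j \in \pi_0 F$. The cone of the resulting map $\Oc_Z \modmod (f_j) \to \Oc_W$ vanishes on $Y_0$. In the first case it is therefore zero, being connective. In the second it is perfect, so it vanishes near $Y_0$.
\end{proof}

\section{Smooth models of derived regular embeddings}

This section contains the geometric core of the article. We treat several embeddings at once.

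\begin{defn}
A \emph{tree} over $P$ consists of derived schemes $V_0 = P, V_1, \dots, V_r$ and, for each $i \geq 1$, a derived regular embedding $V_i \hook V_{i'}$ with $i' < i$. A \emph{smooth model} of it is a tree $N_\bullet$ of smooth schemes over a smooth scheme $M$, together with a morphism $g: P \to M$ and an equivalence of trees $V_\bullet \simeq N_\bullet \times_M P$.
\end{defn}

\noindent Removing from $M$ a closed subset disjoint from $g(P)$ gives another smooth model. In this way we always arrange that $N_i$ has pure codimension if $V_i$ does.

\begin{thm}\label{ModelThm}
Every tree over $P \in \Cc_k$ has a smooth model in which $g$ is affine.
\end{thm}

\subsection{Graded rings}

Let $S = k[x_0, \dots, x_n]$ with its usual grading, which we call the \emph{weight}. Let $\afr = (a_1, \dots, a_s)$ be generated by homogeneous elements of positive weight, and let $U \subset \Pb^n$ be the complement of $V(\afr)$. For a $\Zb$-graded derived $S$-algebra $R$ put
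$$U_R := \big(\Spec(R) \setminus V(\afr)\big)/\Gb_m.$$
This is affine over $U$. Conversely, a derived scheme $Y$ affine over $U$ is $U_R$ for $R = \tau_{\geq 0} \bigoplus_{d \in \Zb} \Gamma(Y, \Oc(d))$. In the same way, every connective quasi-coherent sheaf on any $U_R$ comes from a connective graded $R$-module.

\begin{lem}\label{CellLem}
Let $B'$ be a Noetherian graded derived $S$-algebra, and let $V \hook U_{B'}$ be a closed embedding with $V$ Noetherian. Then $V \simeq U_B$, where $B$ is obtained from $B'$ by attaching finitely many homogeneous cells in each positive dimension.
\end{lem}
\begin{proof}
Write $V = U_R$ as above. Suppose that we have a factorization $B' \to B^{(m)} \to R$, and that the fibre $F$ of the second map is $m$-connective over $U$. For $m = 0$ we take $B^{(0)} = B'$. The sheaf associated to $\pi_m F$ is coherent, so it is generated by finitely many homogeneous elements of $\pi_m F$. Attaching $(m+1)$-cells along these gives $B^{(m+1)}$. Let $B$ be the colimit.
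\end{proof}

Let $\Kos = S \modmod (a_1, \dots, a_s)$. We call a graded $S$-module $J$ \emph{local} if $\Kos \otimes_S J \simeq 0$. Such a module has no local cohomology along $\afr$, so its weight $0$ part computes the derived global sections of the associated sheaf $\widetilde J$. If $J$ is a connective local $R$-module, then so is $F \otimes_R J$ for every connective $F$. Consequently
\begin{equation}\label{AcyclicEq}
\pi_{-1} \Gamma(U_R, \Fc \otimes \widetilde J) = 0 \quad \text{for every connective quasi-coherent } \Fc.
\end{equation}

\subsection{Extension to a derived complete intersection}

\begin{prop}\label{ThickeningProp}
Let $P \hook U$ be a closed embedding with $P$ Noetherian, and let $V_\bullet$ be a tree over $P$. Then there is a factorization $P \hook P' \hook U$ such that $P' \hook U$ is a derived regular embedding and $V_\bullet$ is pulled back from a tree over $P'$.
\end{prop}
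\begin{proof}
Write $P = U_R$ as in Lemma \ref{CellLem}, and let $K_0$ be the stage at which the $1$-cells have been attached. Then $U_{K_0} \hook U$ is a derived regular embedding, and $K_0 \to R$ has $1$-connective fibre.

\emph{Step 1: making the fibre local.} Suppose that $K \to R$ has $1$-connective fibre $J$. A homogeneous class in $\pi_*(\Kos \otimes J)$ is a map $D \to J$, where $D$ is a shift and twist of the dual of $\Kos$. Thus $D$ is a bounded complex of finite free modules that is acyclic over $U$. Let $C$ be the quotient complex formed by the terms of $D$ in nonnegative degrees. Since $J$ is connective, the map factors through $C$. Over $U$ the complex $C$ is a vector bundle in degree $0$.

Put $K' = K \otimes_{\mathrm{Sym}_S(C)} S$, using the composite $C \to J \to K$. Then $U_{K'} \hook U_K$ is the vanishing locus of a section of a vector bundle. The null-homotopy of $C \to R$ gives a map $K' \to R$, with fibre $J'$ say, and $C \to J \to J'$ is null. Hence our class dies in $\pi_*(\Kos \otimes J')$. Moreover $\pi_0 K' = \pi_0 K$, and $\pi_1 K' \to \pi_1 R$ is surjective, so $J'$ is again $1$-connective.

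The rings obtained from $K_0$ by finitely many such steps are Noetherian, so at each stage $\pi_*(\Kos \otimes J)$ is countably generated. A diagonal enumeration therefore gives a sequence $K_0 \to K_1 \to \cdots$ of such steps in which every class eventually dies. From now on let $K$ be its colimit. The fibre of $K \to R$ is $1$-connective and local, and each $U_{K_m} \hook U$ is a derived regular embedding.

\emph{Step 2: a tower from $R$ to $K$.} Put $R_0 = R$, and suppose that $K \to R_n$ has an $(n+1)$-connective local fibre $J_n$. This map becomes an equivalence after base change to $\Kos$, so $I_n := \Lb_{R_n/K}[-1]$ is local. Let $R_{n+1}$ be the square-zero extension of the $K$-algebra $R_n$ by $I_n$ given by the universal derivation. Then $J_{n+1}$ is the fibre of the composite
$$J_n \to R_n \otimes_K J_n \to I_n,$$
and in particular it is local. The first map has fibre $J_n \otimes_K J_n$. The second has $(n+2)$-connective fibre by the Hurewicz theorem \cite[Proposition 25.3.6.1]{SAG}. Hence $I_n$ is $(n+1)$-connective and $J_{n+1}$ is $(n+2)$-connective.

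\emph{Step 3: lifting.} Suppose that the tree has been lifted to $U_{R_n}$. We lift its members to $U_{R_{n+1}}$ in order. Once $V_{i'}$ has been lifted, the obstruction to lifting $V_i$ lies in
$$\Ext^2(\Nc^\vee[1], \widetilde I_n|_{V_i}) = \pi_{-1}\Gamma(U_{R_n}, \iota_* \Nc \otimes \widetilde I_n),$$
where $\Nc$ is the normal bundle of $V_i$ in $V_{i'}$ and $\iota$ is the embedding of $V_i$ in $U_{R_n}$. This group vanishes by \eqref{AcyclicEq}. The lift is a derived regular embedding by Lemma \ref{LocalLem}.

The connectivity of $J_n$ tends to infinity, so these lifts converge to a diagram over $U_K$. It is a tree, again by Lemma \ref{LocalLem}. It comes from some $U_{K_m}$, which we take as $P'$.
\end{proof}

\subsection{Smoothing}

\begin{prop}\label{SmoothingProp}
Every tree over $U$ has a smooth model in which $g$ is a closed embedding.
\end{prop}

Fix such a tree $V_0, \dots, V_r$. Lemma \ref{CellLem} gives a diagram of graded algebras $B_0 = S$ and $B_{i'} \to B_i$ with $V_i = U_{B_i}$. The sheaves $\Oc_{V_i}$ are bounded, so we may truncate all the $B_i$ in a common large degree. Since $S$ is regular, each $B_i$ is then a perfect $S$-module. For a graded $S$-module $F$ put
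$$T^j_i(F) := \Ext^j_{B_i}(\Lb_{B_i/B_{i'}}, B_i \otimes_S F),$$
taking all weights together.

The cotangent complex here is almost perfect, and for discrete $F$ the second argument is bounded independently of $F$. Hence, on discrete modules, $T^j_i$ commutes with direct sums and localization and preserves finite generation. Over $U$ the module $T^2_i(F)$ vanishes, and $T^1_i(\afr^m)$ gives the normal bundle $\Nc_i$ of $V_i$ in $V_{i'}$.

\begin{lem}\label{VanishingLem}
For all large $m$, the map $T^2_i(\afr^{2m}) \to T^2_i(\afr^m)$ is zero.
\end{lem}
\begin{proof}
Let $\mathcal R = \bigoplus_m \afr^m t^m$ be the Rees algebra. The complex $B_i \otimes_S \mathcal R$ is perfect over $\mathcal R$, so $E = T^2_i(\mathcal R) = \bigoplus_m T^2_i(\afr^m)$ is a finitely generated $\mathcal R$-module. It vanishes after inverting any $a_j$. For large $m$ we therefore have both $\afr^m E = 0$ and $E_{2m} = (\afr^m t^m) E_m$. The map in question sends $(b t^m) e$ to $be$, which is zero.
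\end{proof}

Let $u$ be a finite set of variables with integer weights. We call the degree in $u$ the \emph{order}. Put
$$\Lambda(m) := S + \afr^m \cdot (u) \subset S[u],$$
and let $\Lambda(m)_n$ be the quotient by the terms of order greater than $n$. A \emph{formal deformation} over $\Lambda(m)$ is a compatible system of graded lifts to the rings $\Lambda(m)_n$.

\begin{lem}\label{FormalDefLem}
There are variables $u = u^{(1)} \sqcup \dots \sqcup u^{(r)}$ and a formal deformation of the diagram $B_\bullet$ over $S[u] = \Lambda(0)$ with the following property. When the variables outside $u^{(i)}$ are set to zero, the deformation of $B_0, \dots, B_{i-1}$ is constant, and that of $B_i$ is given to first order by classes generating $\Nc_i$.
\end{lem}
\begin{proof}
Choose $\mu$ so that Lemma \ref{VanishingLem} holds for all $i$ and all $m \geq \mu$. We deform $B_0, \dots, B_i$ over $\Lambda(2^{r-i}\mu)$ by induction on $i$, and at the end we extend scalars to $S[u]$.

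Put $m = 2^{r-i}\mu$, and suppose that $B_0, \dots, B_{i-1}$ have been deformed over $\Lambda(2m)$. Choose homogeneous generators $\xi_l$ of $T^1_i(\afr^m)$. For each of them adjoin a variable $u^{(i)}_l$ of the opposite weight, and extend the given deformations by base change.

Suppose that $B_i$ has been lifted to $\Lambda(m)_{n-1}$, where $n \geq 1$. Let $\Lambda' \subset \Lambda(m)_n$ consist of the elements whose terms of order $n$ have coefficients in $\afr^{2m}$. This is a subring, because a product of two terms of positive order has its coefficient in $\afr^{2m}$. It contains $\Lambda(2m)_n$, so the given lift of $B_{i'}$ is defined over $\Lambda'$.

Now $\Lambda' \to \Lambda(m)_n$ is a map of square-zero extensions of $\Lambda(m)_{n-1}$. On the kernels it is a sum of twists of the inclusion $\afr^{2m} \subset \afr^m$. The obstruction to lifting $B_i$ to $\Lambda(m)_n$ is thus the image of the obstruction for $\Lambda'$ under a sum of copies of $T^2_i(\afr^{2m}) \to T^2_i(\afr^m)$, and so it vanishes. For $n = 1$ we use the torsor structure to choose the lift whose class in the direction $u^{(i)}_l$ is $\xi_l$.
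\end{proof}

\begin{proof}[Proof of Proposition \ref{SmoothingProp}]
\emph{Step 1: completion.} Take the formal deformation of Lemma \ref{FormalDefLem}. Let $S_n = S[u]/(u)^{n+1}$, and let $\widehat S$ be the limit of the $S_n$, formed in each weight separately. The weight $0$ part $H$ of $S[u]$ is a finitely generated $k$-algebra, and each weight part of $S[u]$ is a finite $H$-module. Therefore
$$\widehat S = S[u] \otimes_H \widehat H,$$
where $\widehat H$ is the completion along the ideal of elements of positive order.

Let $\widehat B_i$ be the graded limit of the lifts of $B_i$. Represent the $S$-module $B_i$ by a bounded complex with terms $S \otimes_k F_j$, where the $F_j$ are finitely generated graded projective $k$-modules. Such a representative lifts along each of the nilpotent surjections $S_{n+1} \to S_n$. Passing to the limit, we see that $\widehat B_i$ is perfect over $\widehat S$ and reduces to the given lift over every $S_n$.

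The scheme $Y = U_{S[u]}$ is a vector bundle over $U$, and $\widehat Y := U_{\widehat S} = Y \times_H \widehat H$ contains the zero section $U$. By Lemma \ref{LocalLem}, the derived schemes $\widehat V_i = U_{\widehat B_i}$ form a tree over an open neighbourhood of $U$ in $\widehat Y$.

\emph{Step 2: the Jacobian.} Let $x \in V_i$. Near $x$, equations for $\widehat V_i$ in $\widehat Y$ are obtained by collecting equations for $\widehat V_j \hook \widehat V_{j'}$, with $j$ running through $i, i', i'', \dots$. Consider their partial derivatives at $x$ with respect to the variables $u^{(j)}$ for the same indices $j$. By Lemma \ref{FormalDefLem}, this matrix is block triangular, and the rank of each diagonal block is the number of its equations. So the derivatives of the equations at $x$ are linearly independent.

\emph{Step 3: algebraization.} Since $H$ is excellent, $H \to \widehat H$ is regular. By Popescu's theorem \cite[Tag 07GC]{Stacks}, $\widehat H$ is a filtered colimit of smooth $H$-algebras $H_\lambda$. Each $Y_\lambda = Y \times_H H_\lambda$ is smooth and affine over $Y$, so it lies in $\Sm_k$. For some $\lambda$, the tree $\widehat V_\bullet$ comes from a tree $N_\bullet$ over an open subset $M \subset Y_\lambda$ containing the image of $U$.

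The map $g: U \to M$ is a section of $M \to U$, hence a closed embedding, and $N_\bullet$ pulls back to $V_\bullet$. The partial derivatives of Step 2 define $k$-derivations $\Oc_{M, g(x)} \to \kappa(x)$. So the equations of $N_i$ have independent differentials at $g(x)$, and $N_i$ is classical and smooth over $k$ near $g(x)$. It remains to remove from $M$ the non-smooth loci of the $N_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ModelThm}]
Sections of a power of an ample line bundle give an affine morphism $P \to \Pb^n$, so $P = U_R$ with $U = \Pb^n$. Writing $R$ as a filtered colimit of finitely presented graded algebras exhibits $P$ as a limit of quasi-projective derived $k$-schemes with affine transition maps. The tree comes from a finite stage. We may therefore assume that $P$ is closed in an open subset $U$ of a projective space.

Extend the tree to $P'$ by Proposition \ref{ThickeningProp}. Together with $P' \hook U$ it forms a tree over $U$, which has a smooth model by Proposition \ref{SmoothingProp}. Let $M$ be the member of this model that corresponds to $P'$. The part of the model lying in $M$, with the closed embedding $P \hook P' \hook M$, is the required smooth model.
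\end{proof}

\subsection{Sections and uniqueness}

\begin{prop}\label{SectionProp}
Let $V \hook P$ be a derived regular embedding in $\Cc_k$. Let $L_1, \dots, L_m$ be line bundles on $V$, and let $s_1, \dots, s_l$ be sections of tensor products of them. Then there is a smooth model $N \hook M$ to which the bundles and the sections extend, in such a way that the derived vanishing locus of any subset of the extended sections is smooth.
\end{prop}
\begin{proof}
Apply Theorem \ref{ModelThm} to the tree formed by $V$ and the vanishing loci of the zero sections of the $L_j$. We get $i: N \hook M$, an affine $g: P \to M$, and divisors in $N$ whose line bundles extend the $L_j$. Thus $s = (s_1, \dots, s_l)$ is a section over $V$ of a sum $F$ of line bundles on $N$. Equivalently, it is a map $(i_* F)^\vee \to g_* \Oc_P$. Its source is perfect of Tor-amplitude $\leq 0$, and its target is connective.

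Any such map $K \to \mathcal G$ factors through a vector bundle. Indeed, let $K$ have Tor-amplitude in $[-b, 0]$ with $b > 0$. Choose a sum of line bundles $E_1$ and a map $E_1[-b] \to K$ that is surjective on $\pi_{-b}$. The composite to $\mathcal G$ is null on affine open subsets. Cover $M$ by affine non-vanishing loci of sections of an ample line bundle, and multiply the chosen generators by high powers of each of these sections. The composite is then null, and the map on $\pi_{-b}$ is still surjective. So $K \to \mathcal G$ factors through the cofibre, which has Tor-amplitude in $[-b+1, 0]$. Repeat until $b = 0$.

Dualizing gives a vector bundle $E$ on $M$, a map $E|_N \to F$, and a section $\sigma$ of $g^* E$ mapping to $s$. After adding a summand to $E$, the map $E|_N \to F$ is surjective. Replace $M$ and $N$ by the total spaces of $E$ and $E|_N$, and replace $g$ by $\sigma$. The tautological section of $F$ extends $s$. Its partial vanishing loci are subbundles of $E|_N$, hence smooth.
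\end{proof}

\begin{prop}\label{UniqueProp}
Let $(g_j: P \to M_j,\ N_j \hook M_j)$, $j = 1,2$, be two smooth models of $V \hook P$. Then there exist
\begin{enumerate}
\item a morphism $g: P \to M$ to a smooth scheme, and smooth morphisms $q_j: M \to M_j$ with $q_j g \simeq g_j$;
\item a closed embedding $N_3 \hook M_3$ of smooth schemes, and morphisms $e_j: M \to M_3$ with $e_1 g \simeq e_2 g$,
\end{enumerate}
such that the derived pullbacks $q_j^{-1}(N_j)$ and $e_j^{-1}(N_3)$ agree for $j = 1,2$.
\end{prop}
\begin{proof}
By a limit argument we may assume that $P$ is closed in a smooth scheme $U$. Put $M = M_1 \times M_2 \times U$ and $N'_j = q_j^{-1}(N_j)$. Then $g: P \to M$ is a closed embedding. The pushout $Y = M \sqcup_P M$ is finite over $M$, so it lies in $\Cc_k$.

By patching, the closed embedding $N'_1 \sqcup_V N'_2 \hook Y$ pulls back to $N'_1$ and $N'_2$ on the two copies of $M$. Its cotangent complex is therefore concentrated in degree $1$ at every point, so it is a derived regular embedding \cite[Proposition 2.3.8]{KR}. Let $N_3 \hook M_3$ be a smooth model of it, and let $e_1, e_2$ be the restrictions of $Y \to M_3$ to the two copies of $M$.
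\end{proof}

\section{Spivak's theorem and applications}

We now deduce the results stated in the introduction.

\subsection{Proof of Spivak's theorem}

\begin{defn}\label{OmegaDef}
A \emph{smooth cocycle} $(g, N \to M)$ on $X \in \Cc_k$ consists of a finite product $Q$ of projective spaces over $k$, a morphism $g: Q \times X \to M$, and a projective morphism $N \to M$ in $\Sm_k$ of pure relative dimension $d$. Its degree is $-d - \dim(Q/k)$. The group $\omega^*(X)$ is generated by the isomorphism classes of smooth cocycles, subject to the following relations.
\begin{enumerate}[(R1)]
\item $(g, N_1 \sqcup N_2 \to M) = (g, N_1 \to M) + (g, N_2 \to M)$.
\item If $e: M' \to M$ is a morphism in $\Sm_k$ that is Tor-independent of $N$, and $N \times_M M'$ is smooth, then $(e g, N \to M) = (g, N \times_M M' \to M')$.
\item If $Q'$ is a product of projective spaces, then
$$(\mathrm{id}_{Q'} \times g,\ N \to Q' \times M) = (g, N \to M).$$
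\item For fixed $g$, relation \eqref{DPEq} holds for every projective morphism $W \to \Pb^1 \times M$ in $\Sm_k$ such that $W_0$, $D_1$ and $D_2$ are smooth divisors and $D_1 \cap D_2$ is smooth of codimension $2$.
\end{enumerate}
\end{defn}

Derived pullback respects these relations, so there is a homomorphism
$$\rho: \omega^*(X) \to \Omega^*(X), \qquad (g, N \to M) \mapsto [N \times_M (Q \times X) \to X].$$

\begin{thm}[Spivak's theorem for cobordism rings]\label{SpivakThm}
The map $\rho$ is an isomorphism for every $X \in \Cc_k$.
\end{thm}
\begin{proof}
Let $V \to X$ be projective and quasi-smooth, of pure relative virtual dimension. Choose a closed embedding $V \hook Q \times X$ over $X$. It is a derived regular embedding, so it has a smooth model. Put
$$\sigma(V) := (g, N \hook M) \in \omega^*(X).$$
By Proposition \ref{UniqueProp} and (R2), this does not depend on the model.

\emph{Independence of the embedding.} Any two embeddings can be compared with their product, so it is enough to compare $V \hook Q \times X$ with a lift $V \hook Q' \times Q \times X$. The map $V \to Q'$ is given by line bundles and generating sections. Extend them to a smooth model $N \hook M$ by Proposition \ref{SectionProp}. The locus where the sections fail to generate is closed in $M$ and misses the image of $g$, so we remove it. We obtain a map $N \to Q'$ whose graph $N \hook Q' \times M$ is a smooth model of the lift. Now apply (R3).

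\emph{Additivity.} Suppose that $V = V_1 \sqcup V_2$, and let $N_j \hook M_j$ be models of the $V_j$. In the complement of $N_1 \times N_2$ in $M_1 \times M_2$, the preimages of $N_1$ and $N_2$ are disjoint, and their union is a model of $V$. So $\sigma$ is additive by (R1) and (R2).

\emph{The composite $\sigma\rho$.} Given a smooth cocycle $(g, N \to M)$, choose a closed embedding $N \hook Q' \times M$ over $M$. It is a smooth model of $N \times_M (Q \times X) \hook Q' \times Q \times X$. By (R3),
\begin{equation}\label{SigmaEq}
\sigma\big(N \times_M (Q \times X)\big) = (g, N \to M).
\end{equation}

\emph{Double point relations.} Let $W \to \Pb^1 \times X$ be as in \eqref{DPEq}. Let $s_j$ be the section of $L_j = \Oc(D_j)$ defining $D_j$, and let $s_0$ be the section of $L_1 \otimes L_2$ defining $W_0$. Embed $W$ in $Q \times X$, and extend these data to a smooth model $N \hook M$ by Proposition \ref{SectionProp}. The closed subset $\{s_0 = s_1 s_2 = 0\}$ of $N$ misses the image of $g$, so we remove it from $M$. Then $s_0$ and $s_1 s_2$ define a morphism $N \to \Pb^1 \times M$ as in (R4). Its four terms pull back to the four terms of \eqref{DPEq}. By \eqref{SigmaEq}, $\sigma$ respects this relation.

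Thus $\sigma$ is defined on $\PCob^*(X)$, which is $\Omega^*(X)$ by Proposition \ref{RedundantProp}. We have $\rho\sigma = \mathrm{id}$ by construction, and $\sigma\rho = \mathrm{id}$ by \eqref{SigmaEq}.
\end{proof}

\subsection{The universal property}

\begin{thm}\label{UnivThm}
Let $\Vc \subset \Cc_k$ be admissible, and let $A^*$ be a presheaf of commutative graded rings on $\Vc$ whose restriction to $\Sm_k$ is an oriented cohomology theory. Suppose that $A^*(\Pb^n \times X)$ is free over $A^*(X)$ on $1, h, \dots, h^n$ for all $X \in \Vc$ and all $n$, where $h$ is the hyperplane class.
\begin{enumerate}
\item There is a unique map of presheaves of graded rings $\theta: \Omega^* \to A^*$ on $\Vc$ that commutes with pushforwards in $\Sm_k$.
\item If $A^*$ is an oriented cohomology theory on $\Vc$, then $\theta$ commutes with all pushforwards.
\end{enumerate}
In particular, $\Omega^*$ is the universal oriented cohomology theory on $\Vc$.
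\end{thm}
\begin{proof}
For a product of projective spaces $Q$, the hypothesis identifies $A^*(Q \times X)$ with $A^*(Q) \otimes_{A^*(k)} A^*(X)$. Define $\pi_!: A^*(Q \times X) \to A^*(X)$ by tensoring the pushforward along $Q \to \Spec(k)$ with the identity. These maps are $A^*(X)$-linear, natural in $X$, and compatible with composition. By base change and the projection formula, they agree with the given pushforwards wherever those exist.

Using Theorem \ref{SpivakThm}, define
$$\theta\big(g, N \xrightarrow{f} M\big) := \pi_!\, g^* f_!(1).$$
Relations (R1) and (R2) are respected by the axioms on $\Sm_k$, relation (R3) by the properties of $\pi_!$, and relation (R4) by Lemma \ref{FormalLem}. The map $\theta$ is clearly natural and unital. The product of two smooth cocycles in $\Omega^*(X)$ is represented by
$$Q_1 \times Q_2 \times X \to M_1 \times M_2 \leftarrow N_1 \times N_2.$$
The class of $N_1 \times N_2$ is the exterior product of the classes of the $N_j$, so $\theta$ is multiplicative.

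Suppose now that $A^*$ is oriented on $\Vc$. A projective quasi-smooth morphism in $\Vc$ is the composite of a derived regular embedding and a projection $\Pb^n \times Y \to Y$, and $\theta$ commutes with the latter by its definition. So let $j: X \hook Y$ be a derived regular embedding in $\Vc$, and represent a generator of $\Omega^*(X)$ by $V \hook Q \times X$. By Theorem \ref{ModelThm}, the flag $V \hook Q \times X \hook Q \times Y$ has a smooth model $N_2 \hook N_1 \hook M$. Write $g: Q \times Y \to M$ and $g_1: Q \times X \to N_1$ for the structure maps. They form a derived Cartesian square with all corners in $\Vc$, so
$$(\mathrm{id}_Q \times j)_!\, g_1^* [N_2 \hook N_1] = g^*[N_2 \hook M] \in A^*(Q \times Y).$$
Applying $\pi_!$ gives $j_! \theta[V \to X] = \theta[V \to Y]$. This proves part 2. The same argument on $\Sm_k$ completes the existence in part 1.

Finally, any map as in part 1 commutes with the maps $\pi_!$, because $\Omega^*(Q \times X)$ is generated over $\Omega^*(X)$ by $\Omega^*(Q)$. It is therefore given by the above formula on the generators $\pi_! g^* f_!(1)$.
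\end{proof}

\begin{cor}\label{LMCor}
Let $k$ be a field of characteristic $0$. Among the presheaves of graded rings on quasi-projective $k$-schemes that restrict to Levine--Morel cobordism on $\Sm_k$ and satisfy the projective bundle formula for trivial bundles, $\Omega^*$ is initial.
\end{cor}
\begin{proof}
By \cite{LS,AnBiv,AnBase}, the restriction of $\Omega^*$ to $\Sm_k$ is the theory of Levine and Morel. Apply Theorem \ref{UnivThm}. The resulting map is the identity on $\Sm_k$, by uniqueness in the case $\Vc = \Sm_k$.
\end{proof}

\begin{cor}
On any admissible $\Vc$, the quotient $\Omega^*/\Lb^{<0}\Omega^*$ is the universal oriented cohomology theory with additive first Chern classes.
\end{cor}
\begin{proof}
The quotient inherits the axioms. Since $\theta$ preserves first Chern classes, it preserves the coefficients of the formal group law. These generate the ideal $\Lb^{<0}$, and they vanish in an additive theory.
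\end{proof}

\noindent This quotient is the Chow cohomology proposed in \cite{AnBiv,AnChern}. For singular schemes it can differ from the Chow ring defined by motivic cohomology \cite{AS}.

\subsection{Flat cycles and the moving lemma}

\begin{thm}\label{FlatThm}
For $X \in \Cc_k$, the group $\Omega^*(X)$ is generated by the classes
$$f_!\big(c_1(L_1) \cdots c_1(L_m)\big),$$
where $f: T \to X$ is flat, projective and quasi-smooth, $m \geq 0$, and the $L_j$ are line bundles on $T$.
\end{thm}
\begin{proof}
Let $F(X)$ be the subgroup generated by these classes. It is a subring, and $F$ is stable under pullbacks and flat pushforwards.

It contains the Chern classes of every vector bundle $E$, by induction on the rank. Indeed, \cite[Lemma 3.2]{AnSp} gives a class $\eta$ on $\pi: \Pb(E) \to X$ with $\pi_!(\eta) = 1$, which is a polynomial in classes of projective bundles and Chern classes of $\Oc(-1)$ and $\pi^*E/\Oc(-1)$. Now $c_i(E) = \pi_!(\eta \cdot c_i(\pi^* E))$, and the Whitney formula applies.

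Let $f: V \to X$ be projective and quasi-smooth of relative virtual dimension $d$, and let $\alpha$ be a polynomial in Chern classes of vector bundles on $V$. Suppose that the fibres of $f$ have dimension at most $d + \epsilon$, where $\epsilon \geq 0$. We show that $f_!(\alpha) \in F(X)$ by induction on $\epsilon$; the case $\alpha = 1$ is the theorem.

If $\epsilon = 0$, local equations of $V$ in a scheme smooth over $X$ form a regular sequence on every fibre. Thus $f$ is flat, and we are done.

Let $\epsilon > 0$. Choose an embedding $V \hook \Pb^l \times X$, with normal bundle $\Nc_0$. By (F3), there is a map from $V$ to a product $\mathrm{Gr}$ of Grassmannians such that $\Nc_0$ and the bundles occurring in $\alpha$ are pulled back from $\mathrm{Gr}$. Embed $V$ in $P = \mathrm{Gr} \times \Pb^l \times X$, with codimension $c$ and normal bundle $\Nc$. The bundle $\Nc$ is an extension of $\Nc_0$ by the pullback of the tangent bundle of $\mathrm{Gr}$. Both of these extend to $P$; let $\Nc'$ be the direct sum of their extensions. Likewise $\alpha$ extends to a polynomial $\alpha'$ in Chern classes on $P$.

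Let $B$ be the derived blow up of $\Pb^1 \times P$ along $\infty \times V$. By \cite[Theorem 4.1.5]{KR}, the projection $b: B \to X$ is projective and quasi-smooth of relative virtual dimension $d + c + 1$, and the exceptional divisor is $\Ec = \Pb(\Nc \oplus \Oc)$. The zero section $V \hook \Ec$ is the vanishing locus of a section of $\Nc(1)$, and $\Oc(1)$ is the restriction of $\Oc(-\Ec)$. The Whitney and projection formulas give
$$f_!(\alpha) = b_!\big(c_1(\Oc(\Ec)) \cdot c_c(\Nc'(-\Ec)) \cdot \alpha'\big).$$
The complement of $\Ec$ is open in $\Pb^1 \times P$, and the fibres of $\Ec \to X$ have dimension at most $d + \epsilon + c$. So the fibres of $b$ have dimension at most $(d + c + 1) + (\epsilon - 1)$, and the induction hypothesis applies.
\end{proof}

\begin{cor}[Moving lemma]\label{MovingCor}
Let $X \in \Cc_k$, and let $Y \to X$ be a morphism from a classical Noetherian scheme. Then $\Omega^*(X)$ is generated by cycles $[V \to X]$ for which $V \times_X Y$ is classical. If $X$ is classical, it is generated by classical projective lci morphisms that are Tor-independent of $Y$.
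\end{cor}
\begin{proof}
Call $f: V \to X$ \emph{good} if $V \times_X Y$ is classical. Flat morphisms are good, and by (F2) the good cycles span an $\Lb$-submodule. By Theorem \ref{FlatThm}, it is enough to show that this submodule contains $f_!(c_1(L_1) \cdots c_1(L_m))$ for every good $f$. We use induction on the Krull dimension of $V$. We may assume that $m \geq 1$ and, by the formal group law, that $L_1$ is ample.

Let $\Sigma \subset V$ consist of the generic points of $V$ and the images of the associated points of $V \times_X Y$. Choose a closed specialization of each point of $\Sigma$. For large $n$ and each of these closed points, (F3) gives a section of $L_1^{\otimes n}$ that is nonzero there and zero at the others. The sum of these sections does not vanish anywhere on $\Sigma$. Its vanishing locus $Z_n$ is therefore good, and has smaller dimension than $V$.

By the formal group law, $[Z_{n+1}] - [Z_n]$ is $c_1(L_1)$ times a power series in $c_1(L_1)$ over $\Lb$ with constant term $1$. Inverting this series, as in \cite[Lemma 3.1]{AnSp}, and using the projection formula reduces the claim to $Z_n$ and $Z_{n+1}$.

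The last assertion follows by applying the first to $X \sqcup Y \to X$.
\end{proof}

\end{document}
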